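\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\HM}{\mathrm{HM}}
\newcommand{\CHM}{\mathrm{CHM}}
\newcommand{\CHur}{\mathrm{CHur}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Ext}{Ext}
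\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Id}{Id}

\title{Secondary stability of simple Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $d\ge3$ we consider the Hurwitz spaces of connected degree $d$ covers of a disc with $n$ simple branch points. We prove that they satisfy secondary homological stability, with coefficients in any field. The groups measuring the failure of ordinary stability carry an operator raising $n$ by $3$ and the homological degree by $1$, and this operator is bijective in degrees up to $\frac25n$ minus a constant. For every $d$ the resulting periodic groups are not all zero. Their slope $\frac13$ is the one matching the secondary term $X^{5/6}$ in the count of fields by discriminant. The proof uses comodules over a braided Hopf algebra.
\end{abstract}
\maketitle

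\section{Introduction}
Fix an integer $d\ge3$ and a field $k$. We call a subgroup $G\subseteq\fS_d$ a \emph{Young subgroup} if it is generated by transpositions. Configurations of points in a rectangle of variable width, with a $G$-valued monodromy which is a transposition around each point, form a topological monoid $\HM(G)$. The connected covers form an ideal $\CHM\subset\HM(\fS_d)$, and we denote by $\CHur_n\subset\CHM$ the subspace of covers with $n$ branch points.

Bianchi \cite{Bia} computes the group completion of such a monoid as follows: the bar construction is a relative Hurwitz space; up to a covering, this is again a monoid and can be delooped a second time; and relative Hurwitz spaces are filtered by the norm, which in our case counts branch points. The group completion only retains the stable homology. In this article we study the first \emph{unstable} homology.

\subsection{Statement of results}
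For $m=2,3$ we deloop only the action of the submonoid $\HM(\fS_m)$, i.e. we consider the bar construction $B(\HM(\fS_m),\CHM)$. Let $F_n$ be the union of the simplices involving at most $n$ branch points in total, and let
\[
\cW^m_{n,i}:=H_i(F_n,F_{n-1};k).
\]
These groups count the cells needed to build $\CHM$ as a module over $\HM(\fS_m)$. Since $\HM(\fS_2)$ is the monoid of unordered configuration spaces, the groups $\cW^2_{n,i}$ are the obstructions to ordinary homological stability for the spaces $\CHur_n$.

There is a second way to measure the failure of stability. For a transposition $t$, let $u_t$ be the stabilisation which adds two branch points with monodromy $t$. We denote by $\cV_{n,i}$ the homology of the iterated mapping cone of $u_{(13)}-u_{(23)}$ and $u_{(12)}$ on the chains of $\CHM$, see Notation \ref{nota:Y}. Our main result says that both families of groups are periodic in a range.

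\begin{athm}[Theorem \ref{thm:periodic}]\label{thm:A}
There are a constant $c$, depending only on $d$ and $k$, and linear maps
\[
\zeta\colon\cW^2_{n,i}\to\cW^2_{n+3,i+1},\qquad\quad \xi\colon\cV_{n,i}\to\cV_{n+6,i+2},
\]
which are bijective for $5i\le 2n-c$. Both $\cW^2_{n,i}$ and $\cV_{n,i}$ vanish for $3i\le n-c$.
\end{athm}

The periodicity is not a periodicity of zero groups.

\begin{athm}[Theorem \ref{thm:nonzero}]\label{thm:B}
For all $d\ge3$ and all $k$ there is a class in $\cW^2$ which is not killed by any power of $\zeta$, and a class in $\cV$ which is not killed by any power of $\xi$.
\end{athm}

Both operators are constructed using only covers of degree $3$. They control all other degrees because of the following theorem.

\begin{athm}[Theorem \ref{thm:cells}]\label{thm:C}
There is a constant $c$, depending only on $d$ and $k$, such that $\cW^3_{n,i}=0$ for $5i\le2n-c$.
\end{athm}

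Using also the stable rational homology computed in \cite{Bia,RW}, we deduce that the Betti numbers $\dim H_i(\CHur_n;\bQ)$ are bounded along each line $3i-n=\mathrm{const}$, and are infinitely often non-zero along one of these lines (Corollary \ref{cor:betti}).

\subsection{Outline of the article}
In Section \ref{sec:deloop} we describe the Hopf algebra Koszul dual to the chains on $\HM(G)$, and use it to form tensor products of modules over $\HM(G)$. In Section \ref{sec:three} we construct the periodicity operators for $d=3$; for general $d$ we obtain one operator for each triple of sheets.

In Section \ref{sec:line} we prove that coning off all these operators gives a vanishing line of slope $\frac25$. We add one sheet at a time, and compare the algebra responsible for the new sheet with the nil-Coxeter algebra of an infinite Coxeter group.

In Section \ref{sec:connected} we show that a single triple suffices for connected covers, and deduce Theorems \ref{thm:A} and \ref{thm:C}. In Section \ref{sec:nonzero} we prove Theorem \ref{thm:B}, using the cubic relation satisfied by the Dunkl elements.

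\subsection{Motivation}
Homological stability for Hurwitz spaces was proved by Ellenberg, Venkatesh and Westerland \cite{EVW} under a hypothesis which holds for $d=3$, and by Landesman and Levy \cite{LL} in general. It accounts for the main term in the number of extensions of $\mathbb F_q(t)$ of discriminant $X=q^n$. The count of cubic number fields has a secondary term of order $X^{5/6}$ \cite{BST,TT}, as does the smoothed count of quartic fields \cite{ST}, and Venkatesh asked for the topological meaning of such terms \cite[Problem 5]{GW}. A homology class of degree $i$ contributes at most $q^{n-i/2}$ to the trace formula, so one expects periodic families of classes along the slope $i=n/3$. This would be a secondary stability, in the sense of Galatius, Kupers and Randal-Williams \cite{GKRW}.

The closest earlier results are the following. \c Stefan and Vay \cite{SV} found a polynomial generator of bidegree $(n,i)=(6,2)$ in the cohomology of the Nichols algebra of $\fS_3$. Chang \cite{Cha} related the Nichols algebras for $d\le5$ to compactified Hurwitz spaces, and computed the invariant part of the cohomology for $d=4$. For Hurwitz spaces themselves, Ma \cite{Ma} observes by computer that for $d=3$ the stable range seems to repeat under $(n,i)\mapsto(n+6,i+2)$, and points out that no secondary stability is known. Theorems \ref{thm:A} and \ref{thm:B} establish it for simple covers of every degree. We do not compute the periodic groups and we do not study the action of Frobenius on them, so we make no claim about secondary terms in point counts.

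Several ideas are borrowed. The chain model is that of \cite{ETW}. Detecting vanishing lines and periodicity on small subalgebras is classical for the Steenrod algebra \cite{Ada,AD}; see \cite{RW2} for this point of view in homological stability. The strategy of Section \ref{sec:connected}, in which each operator is either coned off or inverted and the result is compared with a subgroup, is the one used in \cite{LL} for ordinary stability. Subalgebras generated by sets of transpositions and their freeness properties are studied in \cite{MS,BLM}, and the complex in Lemma \ref{lem:star} imitates the Davis complex \cite{Dav}.

\tableofcontents

\section{Deloopings and comodules}\label{sec:deloop}
In this section we fix a Young subgroup $G$. Vector spaces are graded by a \emph{weight} $n\in\mathbb Z$, a \emph{degree} $i\in\mathbb Z$ and a \emph{monodromy} $\omega\in G$. We call $(n,i)$ the \emph{bidegree}. Morphisms preserve the monodromy, but may shift the bidegree.

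\subsection{The Hopf algebra of the delooping}
\begin{defn}
We let $U=U_G$ be the free associative $k$-algebra on the transpositions $t\in G$, where $t$ has bidegree $(1,1)$ and monodromy $t$. We denote by $\mathbf a\mapsto{}^g\mathbf a$ the letterwise conjugation by $g\in G$. We make $U\ot U$ into an algebra by
\[
(\mathbf a\ot\mathbf b)(\mathbf a'\ot\mathbf b')=\pm\,\mathbf a\cdot{}^{\omega(\mathbf b)}\mathbf a'\ot\mathbf b\mathbf b',
\]
with the Koszul sign, and let $\Delta\colon U\to U\ot U$ be the algebra map $t\mapsto t\ot1+1\ot t$. Thus $U$ is a braided Hopf algebra. We denote by $A=A_G$ its cobar construction.
\end{defn}

A basis of $A$ is given by sequences of non-empty words. A sequence of $s$ words of total length $n$ has bidegree $(n,n-s)$, and is dual to a cell of configurations lying on $s$ vertical lines. By \cite[Theorem 1.3]{ETW} the homology of $A$ is the Pontryagin ring of $\HM(G)$. More precisely, the weight $n$ part of $A$ is obtained from the Fox--Neuwirth free resolution for the braid group $\mathrm{Br}_n$, and concatenation comes from associative maps of resolutions covering $\mathrm{Br}_n\times\mathrm{Br}_{n'}\to\mathrm{Br}_{n+n'}$. Hence $A$ is a model for the differential graded algebra of chains on $\HM(G)$, compatibly with the decomposition into components.

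In particular $U=\Tor^A(k,k)$ is the first page of the spectral sequence of the norm filtration on $B\HM(G)$. The product of $U$ stacks columns vertically, and is the algebraic counterpart of the second multiplication in \cite{Bia}.

We denote by $A_G^\circ\subseteq A_G$ the ideal spanned by sequences whose letters generate $G$, and abbreviate $U_{\fS_m}$ as $U_m$. Writing $\ot_\tau$ for the twisted tensor product, we have
\begin{equation}\label{eq:W}
\cW^m=\Tor^{A_{\fS_m}}(k,A^\circ_{\fS_d})=H(U_m\ot_\tau A^\circ_{\fS_d}).
\end{equation}

\subsection{Comodules}
Let $\fA=\fA_G$ be the graded dual algebra of the coalgebra $U$, and let $x_t\in\fA$ be dual to the letter $t$. If $\Lambda\subseteq\fA$ is a graded subalgebra, then $\Lambda^*$ is a quotient coalgebra of $U$. Up to regrading and signs, a differential graded left $\Lambda^*$-comodule is a complex of locally nilpotent right $\Lambda$-modules; we just call it a \emph{complex}.

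\begin{nota}
We denote by $\cD_\Lambda$ the coderived category of complexes, and by $E^\Lambda(Z)$ the homology of the cobar complex of $\Lambda^*$ with coefficients in $Z$. For $\Lambda=\fA$ we write $\cD=\cD(G)$ and $E=E_G$. We denote by $k_g$ the one-dimensional comodule of bidegree $(0,0)$ and monodromy $g$, and by $\one$ the one of trivial monodromy. Thus $E^\Lambda(\one)_{n,i}=\Ext_\Lambda^{n-i,n}(k,k)$. For a self-map $f$ of $Z$ we write $Z/f$ for its cone and $Z[f^{-1}]$ for its mapping telescope.
\end{nota}

We use the following standard facts on Koszul duality \cite[Sections 4--6]{Pos}.
\begin{itemize}
\item[(K1)] Exact functors preserving direct sums descend to coderived categories. The functor $E^\Lambda$ commutes with filtered unions and detects zero objects; its part of monodromy $g$ is the space of morphisms out of $k_g$.
\item[(K2)] If $Z$ is cofree as a graded comodule, then $E^\Lambda(Z)$ is the homology of its primitives. By homotopy transfer, every $Z$ is isomorphic to a cofree complex $\Lambda^*\ot E^\Lambda(Z)$ whose differential vanishes on primitives.
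\item[(K3)] The functor $N\mapsto U\ot_\tau N$ is an equivalence from the derived category of left $A$-modules to $\cD$, and $E(U\ot_\tau N)=H(N)$.
\end{itemize}
Every complex is a filtered union of finite-dimensional ones, and these are iterated extensions of shifts of the objects $k_g$. We refer to this as \emph{d\'evissage}.

The product of $U$ makes the tensor product of two complexes into a complex, with coaction
\begin{equation}\label{eq:tensor}
y\ot y'\mapsto\sum\pm\, y_{(-1)}\cdot{}^{\omega(y_{(0)})}y'_{(-1)}\ot y_{(0)}\ot y'_{(0)}.
\end{equation}
Note that $Z\ot k_g$ is a regrading of $Z$, and $k_g\ot Z\ot k_{g^{-1}}$ is the conjugate of $Z$ by $g$. By d\'evissage, the tensor product descends to a monoidal structure on $\cD$, which is not symmetric.

An object is \emph{cellular} if it is built from shifts of $\one$ by cones and direct sums, and \emph{finite} if finitely many cones suffice. The graded commutative ring of self-maps $\theta$ of $\one$ acts on each object \emph{on the left} by $\theta\ot\Id$, and \emph{on the right} by $\Id\ot\theta$. It contains the classes $u_t=[t]^2\in H(A)$, of bidegree $(2,0)$.

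\begin{lem}\label{lem:formal}
Let $\theta$ be a self-map of $\one$, and let $Z,Z'\in\cD$.
\begin{enumerate}
\item If $Z\ot Z'=0$, then $Z\ot F\ot Z'=0$ for all cellular $F$.
\item For finite $F,F'$, both actions of $\theta$ on $F\ot\one/\theta\ot F'$ are nilpotent.
\item On the part of monodromy $g$ of $E(Z)$, the right action of $\theta$ agrees with the left action of ${}^g\theta$.
\item If $f$ is a self-map of $Z$ with $Z/f=0$ and $Z[f^{-1}]=0$, then $Z=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (4) are clear. By naturality, either action of $\theta$ on $\one/\theta$ factors both through the top cell and through the bottom cell, so it squares to zero; nilpotence of a natural transformation passes to extensions, whence (2). Both maps in (3) are precomposition with $\Id_{k_g}\ot\theta={}^g\theta\ot\Id_{k_g}$.
\end{proof}

\subsection{Admissible subalgebras}
\begin{defn}
A graded subalgebra $\Lambda\subseteq\fA$ is \emph{admissible} if its annihilator is a right ideal of $U$.
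\end{defn}

\begin{lem}\label{lem:free}
The subalgebra generated by any set of elements $x_t$ is admissible. If $\Lambda'\subseteq\Lambda$ are admissible, then $\Lambda$ is free as a left and as a right $\Lambda'$-module.
\end{lem}
We defer the proof to Appendix \ref{app:free}. For $\Lambda$ admissible, formula \eqref{eq:tensor} defines an object $V\ot Z\in\cD_\Lambda$ for $V\in\cD_\Lambda$ and $Z\in\cD$. Restriction to $\Lambda$ has an exact right adjoint $\Coind V=U\,\square_{\Lambda^*}V$. The natural map $\Coind(V)\ot Z\to\Coind(V\ot Z)$ is an isomorphism for $Z=k_g$, hence for all $Z$, and we obtain
\begin{equation}\label{eq:coind}
E(\Coind(V)\ot Z)\cong E^\Lambda(V\ot Z).
\end{equation}

\begin{ex}\label{ex:B}
Let $\fB=\fB_G$ be the subalgebra generated by all $x_t$, i.e. the Nichols algebra. It is a Hopf subalgebra, so $\cD_\fB$ is monoidal, Lemma \ref{lem:formal} holds in it, and the restriction $\rho\colon\cD\to\cD_\fB$ is a monoidal functor.
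\end{ex}

\begin{ex}\label{ex:KP}
Let $P\subseteq G$ be a Young subgroup. The inclusion $U_P\subseteq U$ gives a monoidal functor $\cD(P)\to\cD(G)$, which we omit from the notation. The projection $U\to U_P$, killing all words with a letter outside $P$, exhibits $\fA_P$ as an admissible subalgebra. We write $E_P=E^{\fA_P}$ and $K_P=\Coind\one$. Under (K3), $K_P$ corresponds to the quotient module $A_P$ of $A$.

The restriction of a complex to $\fA_P$ splits according to the cosets $Pg$. For a cellular object only the coset $P$ contributes, so cellular objects restrict to cellular objects of $\cD(P)$, compatibly with tensor products. Moreover, if all monodromies of a complex $V$ lie in $P$, then
\begin{equation}\label{eq:commute}
V\ot K_P\cong K_P\ot V:
\end{equation}
the counit of $K_P$ gives maps from both sides to the coinduction of the restriction of $V$, and these are isomorphisms by d\'evissage.
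\end{ex}

\begin{ex}\label{ex:LP}
The right ideal of $U$ generated by the transpositions of $P$ is a coideal. Its annihilator is an admissible subalgebra $\Lambda_P$, whose weight one part is spanned by the $x_t$ with $t\notin P$. Both the left and the right $\Lambda_P^*$-primitives of $U$ contain $U_P$, and are equal to $U_P$ by Lemma \ref{lem:free} and a count of dimensions. Thus $\Coind\one=U_P$.
\end{ex}

\begin{nota}\label{nota:C}
We let $C=U\ot_\tau A^\circ_{\fS_d}\in\cD(\fS_d)$. Then $E(C)_{n,i}=H_i(\CHur_n;k)$, and Example \ref{ex:LP}, together with \eqref{eq:W}, \eqref{eq:coind} and (K2), gives $E(U_m\ot C)\cong\cW^m$.
\end{nota}

\subsection{Vanishing lines}
\begin{defn}
A bigraded vector space is \emph{steep} if both $n$ and $5i-2n$ are bounded below on its support. It is \emph{$\lambda$-bounded} if $i-\lambda n$ is bounded below on its support. We use the same words for an object $Z$ if they apply to $E(Z)$.
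\end{defn}
Steep objects are $\frac13$-bounded. Both properties are preserved by tensoring with finite objects. By d\'evissage, they are also preserved by tensoring on the left with a comodule concentrated in bidegrees $(n,n)$ with $n\ge0$; by \eqref{eq:coind}, they are therefore preserved by restriction to admissible subalgebras.

\begin{lem}\label{lem:uncone}
Let $f$ be a self-map of $Z$, and let the weights of $E(Z)$ be bounded below.
\begin{enumerate}
\item If $f$ has bidegree $(2,0)$ or $(6,2)$, if $Z/f$ is steep and if $Z[f^{-1}]=0$, then $Z$ is steep.
\item If the bidegree of $f$ is a positive multiple of $(3,1)$ and $Z/f$ is $\frac13$-bounded, then so are $Z$ and $Z[f^{-1}]$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), each non-zero class has an iterate which is a non-zero element of $\ker f$, and so comes from $E(Z/f)$; and applying $f$ decreases $5i-2n$. In (2), each non-zero class is an iterate of a class with non-zero image in $E(Z/f)$; and applying $f$ preserves $3i-n$.
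\end{proof}

\begin{lem}\label{lem:product}
Let $V\in\cD(P)$ and $Z\in\cD(G)$, and let the weights of $E_P(V)$ and $E(Z)$ be bounded below. Then $E(V\ot Z)$ is a subquotient of $E_P(V)\ot E(U_P\ot Z)$, as a bigraded vector space.
\end{lem}
\begin{proof}
Replace $V$ and $Z$ by the models from (K2), and filter $V=U_P\ot E_P(V)$ by the weight of the second factor. The quotients are sums of shifts of $U_P\ot k_g\cong k_g\ot U_P$ with $g\in P$, and the induced filtration of the cobar complex of $V\ot Z$ is finite in each weight.
\end{proof}

For a bounded chain complex $D$ of right $\Lambda$-modules of finite type, we denote by $\Ext_\Lambda(D,Z)$ the homology of the two-sided cobar complex of $D^*$ and $Z$. If $\Lambda$ is free over a graded subalgebra $\Lambda'$, then $\Ext_\Lambda(k\ot_{\Lambda'}\Lambda,Z)=E^{\Lambda'}(Z)$.

\begin{lem}\label{lem:detect}
Let $D$ be concentrated in weights $n\ge0$. Assume that its homology in weight $0$ is $H_0=k$, and that $H_s(D)$ vanishes in all weights $0<n<\frac53(s+1)$.
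\begin{enumerate}
\item If $\Ext_\Lambda(D,Z)$ is steep and the weights of $E^\Lambda(Z)$ are bounded below, then $E^\Lambda(Z)$ is steep.
\item If $\Ext_\Lambda(D,Z)=0$ and $E^\Lambda(Z)$ is $\lambda$-bounded with $\lambda\le\frac13$, then $E^\Lambda(Z)=0$.
\item The map $E^\Lambda(\one)\to\Ext_\Lambda(D,\one)$ is bijective in degree $0$ and surjective in degree $1$.
\end{enumerate}
In particular, this applies to $D=k\ot_{\Lambda'}\Lambda$ whenever $\Lambda$ is free over $\Lambda'$ and the two algebras agree in weight one.
\end{lem}
\begin{proof}
Let $D_+\subset D$ be the part of positive weight. There is an exact sequence
\[
\Ext_\Lambda(D_+,Z)_{n,i+1}\to E^\Lambda(Z)_{n,i}\to\Ext_\Lambda(D,Z)_{n,i}\to\Ext_\Lambda(D_+,Z)_{n,i}.
\]
The increasing filtration of $D_+^*$ by weight shows that $\Ext_\Lambda(D_+,Z)$ is a subquotient of a sum of copies of $E^\Lambda(Z)$, shifted by the bidegrees $(m,m-s)$ for which $H_s(D)$ is non-zero in weight $m>0$. By hypothesis $m-s-1\ge\frac25m$, and in particular $m-s\ge2$; this gives (3). If $E^\Lambda(Z)_{n,i}\ne0$ and $\Ext_\Lambda(D,Z)_{n,i}=0$, then $E^\Lambda(Z)$ is non-zero in a bidegree $(n-m,i-j)$ with $m>0$ and $j\ge\frac25m$. For (1), apply this to a class of least weight below the vanishing line of $\Ext_\Lambda(D,Z)$. For (2), note that each such step decreases $i-\lambda n$ by at least $\frac1{15}$.
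\end{proof}

\section{Covers of degree three}\label{sec:three}
\subsection{Relations in low weight}
For transpositions $a,b$, the middle terms of $\Delta(ab)$ are $a\ot b-{}^ab\ot a$. Dualising, we obtain
\begin{equation}\label{eq:rel}
x_a^2=0,\qquad x_ax_{a'}=-x_{a'}x_a,\qquad x_ax_b+x_bx_c+x_cx_a=0,
\end{equation}
where $a'$ is disjoint from $a$, and $a,b,c$ are the three transpositions of a copy of $\fS_3$, in any order. Multiplying the last relation by $x_a$ on the right and by $x_b$ on the left, we deduce $x_ax_bx_a=x_bx_ax_b$.

\begin{lem}\label{lem:nonzero}
If $a\ne b$ and $b\ne c$ are transpositions moving a common point, then $x_ax_bx_c\ne0$.
\end{lem}
\begin{proof}
The component of the iterated coproduct of the word $abc$ in weights $(1,1,1)$ is a signed sum of
\[
(a,b,c),\ ({}^ab,a,c),\ (a,{}^bc,b),\ ({}^ab,{}^ac,a),\ ({}^{ab}c,a,b),\ ({}^{ab}c,{}^ab,a).
\]
Since ${}^ab$ and ${}^bc$ fix the common point and $a\ne b$, only the first term equals $(a,b,c)$.
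\end{proof}

\subsection{The periodicity classes}
In the rest of the section $G=\fS_3$, and we let $t=(12)$, $a=(13)$ and $b=(23)$. Let $R=E(\one)_{*,0}$ be the ring of components. By the classical theorem of Clebsch and L\"uroth, a component of connected covers is determined by its weight and monodromy. Hence $\dim R_n=1,3,5,6,6,\dots$ for $n=0,1,2,\dots$.

\begin{nota}\label{nota:Y}
We let $u=u_t$, $w=u_a-u_b$ and $Y=\one/u\ot\one/w\in\cD(\fS_3)$. The groups from the introduction are $\cV=E(Y\ot C)$, computed in $\cD(\fS_d)$.
\end{nota}
All components of weight $4$ other than $u_a^2$ and $u_b^2$ are multiples of $u$, so
\begin{equation}\label{eq:R4}
R_4=uR_2+k\,wu_a+k\,wu_b.
\end{equation}
By Lemma \ref{lem:formal}(2), all of $u_t,u_a,u_b$ act nilpotently on $Y$.

Let $N\subset\fB$ be the subalgebra generated by $x_a$ and $x_b$. By Lemma \ref{lem:nonzero} it has dimension $6$, and is the quotient of $\tilde N=k\langle x_a,x_b\rangle/(x_a^2,x_b^2)$ by the normal non-zero-divisor $x_ax_bx_a-x_bx_ax_b$. The algebra $\Ext_{\tilde N}(k,k)=R':=k[a,b]/(ab)$ is generated in weight one, so $E^N(\one)$ surjects onto it. The change of rings sequence then gives a normal non-zero-divisor
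\[
z\in E^N(\one)_{3,1},\qquad E^N(\one)/(z)=R',
\]
and $z$ has monodromy $t$.

By \eqref{eq:rel} we have $\fB=N+Nx_t$, so $\fB$ is free of rank $2$ over $N$. For $Z\in\cD_\fB$, the two-dimensional module $k\ot_N\fB$ gives a long exact sequence
\begin{equation}\label{eq:les}
E^\fB(Z)_{n-1,i}\xrightarrow{\ t\ }E^\fB(Z)_{n,i}\to E^N(Z)_{n,i}\xrightarrow{\ \partial\ }E^\fB(Z)_{n-1,i-1}.
\end{equation}
In characteristic zero the next lemma is contained in \cite{SV}.

\begin{lem}\label{lem:chi}
The space $E^\fB(\one)_{6,2}$ is spanned by a class $\chi$ restricting to $z^2$.
\end{lem}
\begin{proof}
We have $E^\fB(\one)_{*,0}=R$ by Lemma \ref{lem:detect}(3), and the cokernel of $t$ on $R$ is $R'$. Therefore the kernel of $t\colon R_{n-1}\to R_n$ has dimension $1$ for $n=3$ and $2$ for $n\ge4$. These are also the dimensions of $E^N(\one)_{n,1}=zR'_{n-3}$. So $\partial$ is injective in degree $1$, the map $t$ is surjective on $E^\fB(\one)_{*,1}$, and this space vanishes by induction on the weight. A similar induction shows $E^\fB(\one)_{n,2}=0$ for $n<6$. Now use \eqref{eq:les} for $(n,i)=(6,2)$.
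\end{proof}

We regard $\chi$ as a self-map of $\one$ in $\cD_\fB$. The following proposition, proved in Appendix \ref{app:lift}, transfers it to Hurwitz spaces.

\begin{prop}\label{prop:lift}
There is a self-map $\xi$ of $Y$ in $\cD(\fS_3)$, of bidegree $(6,2)$, such that $\rho(\xi)=\Id_{\one/u}\ot\chi\ot\Id_{\one/w}$.
\end{prop}

\begin{lem}\label{lem:Lfinite}
Let $L=Y/\xi$. Then $E^\Lambda(L)$ is finite-dimensional for every admissible $\Lambda\subseteq\fB$, and $L$ is steep.
\end{lem}
\begin{proof}
The quotient $E^N(\one)/(z^2)=R'\oplus zR'$ is finite over $k[w]$, as $w$ restricts to $a^2-b^2$. Hence $E^N(\one)$ is a finite module over $k[w,\chi]$ for the right action, and so is $E^N(L)$. Since $\rho L\cong\one/u\ot\one/\chi\ot\one/w$, the elements $u,w,\chi$ act nilpotently on $\rho L$. Thus $E^N(L)$ is finite-dimensional. So is $E^\fB(L)$, by \eqref{eq:les} and because $t^2=u$. The statement for $\Lambda$ follows since $k\ot_\Lambda\fB$ is finite-dimensional. Finally, apply Lemma \ref{lem:detect}(1) to $\fB\subset\fA$.
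\end{proof}

\begin{nota}\label{nota:T}
For a three-element subset $T\subseteq\{1,\dots,d\}$ we transport $Y,\xi,L,\chi$ along the increasing bijection $\{1,2,3\}\to T$, and obtain $Y_T,\xi_T,L_T,\chi_T$ for the group $\fS_T$ and for all larger Young subgroups. By Lemma \ref{lem:chi}, ${}^g\chi_T$ is a non-zero multiple of $\chi_{gT}$. Tensor products over $T$ are taken in a fixed order in which $\max T$ is weakly increasing.
\end{nota}

\section{A vanishing line in every degree}\label{sec:line}
In this section we prove the following proposition.

\begin{prop}\label{prop:steep}
The object $\bigotimes_TL_T\in\cD(\fS_d)$ is steep.
\end{prop}

Fix $m\ge4$, let $G=\fS_m$, and let $\fK\subset\fA$ be generated by the elements $x_j:=x_{(jm)}$ for $j<m$. For $I\subset\{1,\dots,m-1\}$ with $|I|\le2$, let $N_I\subset\fK$ be generated by the $x_j$ with $j\in I$. We will only need to know $\fK$ in weights at most $3$.

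\begin{lem}\label{lem:star}
Let $Z\in\cD(\fS_m)$ be finite. If $E^{N_I}(Z)$ is finite-dimensional for all $I$ with $|I|\le2$, then $U_{m-1}\ot Z$ is steep.
\end{lem}
\begin{proof}
Let $\Gamma$ be the Coxeter group on $m-1$ generators in which the product of any two distinct generators has order $3$, and let
\[
\tilde\fK=k\langle x_1,\dots,x_{m-1}\rangle/(x_j^2,\ x_jx_lx_j-x_lx_jx_l)
\]
be its nil-Coxeter algebra, which has a basis indexed by $\Gamma$. Let $J$ be the kernel of the surjection $\tilde\fK\to\fK$. The basis elements of a given weight $n\le3$ have non-zero images by Lemma \ref{lem:nonzero}, and these images have distinct monodromies. So $J$ is concentrated in weights at least $4$.

Let $\Pi$ be the poset of the sets $I$ with $|I|\le2$, including $\emptyset$; it is contractible. For a left $\tilde\fK$-module $M$ define a chain complex in degrees $s=0,1,2$ by
\[
D_s(M)=\bigoplus_{I_0\subsetneq\dots\subsetneq I_s}k\ot_{N_{I_0}}M,
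\]
with the simplicial differential. The complex $D(\tilde\fK)$ is a direct sum over $\gamma\in\Gamma$. The summand of $\gamma$ is the relative chain complex of $(\Pi,\Pi_\gamma)$, where $\Pi_\gamma$ consists of the sets meeting the left descent set of $\gamma$. A descent set generates a finite group, so for $\gamma\ne1$ it has one or two elements. Accordingly, $\Pi_\gamma$ is a cone, or a union of two cones meeting in a vertex. Hence $D(\tilde\fK)$ is acyclic in positive weights.

By Lemma \ref{lem:free}, $\fK$ is free over each $N_I$, so $0\to D(J)\to D(\tilde\fK)\to D(\fK)\to0$ is exact, and $H_s(D(\fK))\cong H_{s-1}(D(J))$ in positive weights. Thus $D(\fK)$ is acyclic in weights $1,2,3$. In weight $4$ we have $(k\ot_{N_I}J)_4=J_4$ for all $I$, so $D(J)$ computes the homology of $\Pi$ with constant coefficients, and $H_2(D(\fK))=0$.

Therefore the complex of right $\fK$-modules $D(\fK)$ satisfies the hypotheses of Lemma \ref{lem:detect}. The space $\Ext_\fK(D(\fK),Z)$ is assembled from finitely many of the spaces $E^{N_I}(Z)$, so it is finite-dimensional, and $E^\fK(Z)$ is steep. Finally, $\fK\subset\Lambda_{\fS_{m-1}}$ are admissible and agree in weight one. A second application of Lemma \ref{lem:detect}, with Example \ref{ex:LP} and \eqref{eq:coind}, concludes the proof.
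\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:steep}]
We show by induction on $m\ge3$ that $V_m=\bigotimes_{\max T\le m}L_T$ is steep in $\cD(\fS_m)$. The case $m=3$ is Lemma \ref{lem:Lfinite}. For $m\ge4$ write $V_m=V_{m-1}\ot Z$ with $Z=\bigotimes_{\max T=m}L_T$. Given $I$, choose $T\supseteq I$ with $\max T=m$. Then $Z$ is a finite extension of shifts of $L_T$, so $E^{N_I}(Z)$ is finite-dimensional by Lemma \ref{lem:Lfinite}. Now apply Lemmas \ref{lem:star} and \ref{lem:product}.
\end{proof}

\section{Connected covers}\label{sec:connected}
We treat the primary operators $u_t$ and the secondary operators $\xi_T$ simultaneously. Roughly speaking, we show that on connected covers one cannot invert some of them and cone off the others without obtaining zero.

\begin{nota}
Fix $r\in\{2,3\}$, and let $T$ range over the $r$-element subsets of $\{1,\dots,d\}$. For $r=3$ we use Notation \ref{nota:T} and let $\lambda=\frac13$. For $r=2$ we let $\lambda=0$, $Y_T=\one$ and $\xi_T=\chi_T=u_t$, where $t$ generates $\fS_T$. In both cases we write $L_T=Y_T/\xi_T$ and $M_T=Y_T[\xi_T^{-1}]$. For a set $\Sigma$ of $r$-element subsets we define
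\[
\kappa_\Sigma=\bigotimes_TZ_T,\qquad Z_T=M_T\ \text{ for }T\in\Sigma,\qquad Z_T=L_T\ \text{ for }T\notin\Sigma.
\]
All these objects are cellular, and we use the same symbols for their restrictions to Young subgroups.
\end{nota}

\subsection{Comparison with a subgroup}
\begin{lem}\label{lem:kappa}
Let $G$ be a Young subgroup, and let $Z\in\cD(G)$.
\begin{enumerate}
\item The object $\kappa_\Sigma\in\cD(G)$ is $\lambda$-bounded.
\item If $P\subseteq G$ is a Young subgroup and $\fS_T\not\subseteq P$, then $E_P(M_T\ot Z)=0$.
\item If $r=3$, then $\one[\theta^{-1}]\ot Z\ot\kappa_\Sigma=0$ for each linear combination $\theta$ of the $u_t$. The same holds with $\bigotimes_t\one/u_t$ in place of $\kappa_\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear for $r=2$. For $r=3$ we may assume $G=\fS_d$. By Proposition \ref{prop:steep} and Lemma \ref{lem:uncone}(2), $\bigotimes_TY_T$ is $\frac13$-bounded, and $\kappa_\Sigma$ is obtained from it by taking cones and telescopes of maps of bidegree $(6,2)$.

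In (2) we may assume $Z=\one$ by d\'evissage. The restricted coaction on $M_T$ factors through $U_{P\cap\fS_T}$, so we may also assume $P\subsetneq\fS_T$. For $r=2$ the map $\xi_T$ restricts to zero. For $r=3$ the group $P$ has order at most $2$, and $E^{\fB_P}(\one)$ is either $k$ or a polynomial ring $k[t]$ with $t^2=u_t$. Since $u_t$ is nilpotent on $Y_T$, the space $E^{\fB_P}(Y_T)$ is finite-dimensional. So $E_P(Y_T)$ is steep by Lemma \ref{lem:detect}, and its colimit along a map of bidegree $(6,2)$ vanishes.

In (3) we reduce to $Z=k_g$ by d\'evissage, and to $Z=\one$ by conjugating $\theta$. Each $u_t$, and hence $\theta$, acts nilpotently on $\bigotimes_TY_T$ and on $\bigotimes_t\one/u_t$.
\end{proof}

\begin{lem}\label{lem:mackey}
Let $P\subseteq G$ be Young subgroups. The restriction of $K_P/\one$ to $\fA_P$ has an exhaustive increasing filtration whose quotients are sums of shifts of restrictions of $k_{ps}\ot K_P$, where $p\in P$ and $s\in G\setminus P$ is a transposition.
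\end{lem}
\begin{proof}
Consider $U$ as a $U_P$-bicomodule. A word outside $U_P$ can be written uniquely as $\mathbf a\,s\,\mathbf b$, with $\mathbf a$ a word in $U_P$ and $s\notin P$ a letter. Neither coaction can remove this letter $s$: on its way to the left it is only conjugated by elements of $P$, and on its way to the right it is unchanged. For the same reason neither coaction can increase the length of $\mathbf a$. So this length defines a filtration of $U/U_P$ by sub-bicomodules. On the associated graded both coactions only affect $\mathbf b$, and we obtain a sum of shifts of $k_{\omega(\mathbf a)s}\ot U$. These, and $U_P$, are cofree right $U_P$-comodules by Lemma \ref{lem:free}. Hence taking right primitives is exact on the filtration, and it sends $U$ to $K_P$ and $U_P$ to $\one$.
\end{proof}

\begin{prop}\label{prop:compare}
Let $G$ be a Young subgroup, let $H\subseteq G$ be the stabiliser of $\Sigma$, and let $P$ be generated by the transpositions in $H$. Then $E_G(\kappa_\Sigma)\to E_P(\kappa_\Sigma)$ is bijective.
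\end{prop}
\begin{proof}
We work in $\cD(G)$, write $\kappa=\kappa_\Sigma$, and have to prove that $Z=(K_P/\one)\ot\kappa$ vanishes. By Lemma \ref{lem:kappa}(2) we may assume $\fS_T\subseteq G$ for all $T\in\Sigma$, since otherwise $\kappa=0$.

We first claim that
\begin{equation}\label{eq:Lkills}
L_T\ot\kappa=0\quad\text{and}\quad L_T\ot K_P\ot\kappa=0\qquad\text{for }T\in\Sigma.
\end{equation}
The object $\rho(L_T\ot\kappa)$ is a product of cellular factors, among which are $\one/\chi_T$ and $\one[\chi_T^{-1}]$; it vanishes by Lemma \ref{lem:formal}. Since $L_T\ot\kappa$ is $\lambda$-bounded, it vanishes by Lemma \ref{lem:detect}(2). If $\fS_T\subseteq P$, the second equality follows from \eqref{eq:commute}; otherwise already $K_P\ot\kappa=0$, by Lemma \ref{lem:kappa}(2).

Next we show $E_P(Z)=0$. By Lemma \ref{lem:mackey} it suffices to prove the vanishing of
\[
E_P(k_{ps}\ot K_P\ot\kappa)\cong E_{sPs}(K_P\ot\kappa)
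\]
for each transposition $s\in G\setminus P$. We may assume $K_P\ot\kappa\ne0$, so that each $T\in\Sigma$ lies in a single orbit of $P$. Since $s\notin H$, there is $T\in\Sigma$ with $sT\ne T$. Then $s$ exchanges a point of $T$ with a point in a different orbit of $P$, so $\fS_T\not\subseteq sPs$. By \eqref{eq:Lkills} and Lemma \ref{lem:kappa}(2),
\[
E_{sPs}(Y_T\ot K_P\ot\kappa)\cong E_{sPs}(M_T\ot K_P\ot\kappa)=0.
\]
For $r=3$, the two factors of $Y_T$ can be removed by Lemma \ref{lem:kappa}(3), as in Lemma \ref{lem:formal}(4). Thus $E_P(Z)=0$, and by further restriction $E^{\fB_P}(Z)=0$.

Now we show that all monodromies of $E^\fB(Z)$ lie in $H$. For $T\in\Sigma$ we have $\rho L_T\ot\rho Z=0$ by \eqref{eq:Lkills}. Removing two factors as before if $r=3$, we get $\one/\chi_T\ot\rho Z=0$, i.e. the left action of $\chi_T$ on $E^\fB(Z)$ is invertible. For $T\notin\Sigma$ with $\fS_T\subseteq G$ we have $\rho\kappa\ot\one[\chi_T^{-1}]=0$, so the right action of $\chi_T$ is locally nilpotent. Given $g\in G\setminus H$, choose $T\notin\Sigma$ with $gT\in\Sigma$. By Lemma \ref{lem:formal}(3), the right action of $\chi_T$ on the part of monodromy $g$ is both invertible and locally nilpotent, so this part vanishes.

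Finally, let $\Lambda\subseteq\fB$ be the subalgebra of elements with monodromy in $H$. Use (K2) to replace $\rho Z$ by $\fB^*\ot E^\fB(Z)$, and let $Z'$ be the part of this complex with monodromy in $H$; it is a direct summand of the restriction to $\Lambda$. By the previous paragraph $Z'=\Lambda^*\ot E^\fB(Z)$, so $E^\Lambda(Z')=E^\fB(Z)$, which is $\lambda$-bounded. The algebra $\Lambda$ is free over $\fB_P$, being a summand of $\fB$, and agrees with $\fB_P$ in weight one. Since $E^{\fB_P}(Z')=0$, Lemma \ref{lem:detect}(2) gives $E^\fB(Z)=0$. Applying it once more to $\fB\subseteq\fA$, we get $Z=0$.
\end{proof}

From now on we work in $\cD(\fS_d)$.

\begin{cor}\label{cor:support}
If $\Sigma$ is neither empty nor the set of all $r$-element subsets, then $C\ot\kappa_\Sigma=0$. If $\Sigma$ is the set of all $r$-element subsets, then $C\ot\kappa_\Sigma\cong\kappa_\Sigma$.
\end{cor}
\begin{proof}
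Let $C_G$ correspond under (K3) to the $A_{\fS_d}$-module $A_G^\circ$. Sorting basis elements by the subgroup generated by their letters, we see that $K_G$ is a finite extension of the objects $C_{G'}$ for $G'\subseteq G$, each occurring once.

In the first case, the transpositions stabilising $\Sigma$ generate a proper Young subgroup $Q\subset\fS_d$. By Proposition \ref{prop:compare}, the fibre of $K_G\to K_{G\cap Q}$ is killed by $-\ot\kappa_\Sigma$. This fibre is an extension of the $C_{G'}$ with $G'\subseteq G$ and $G'\not\subseteq Q$. By induction on $G$ we get $C_G\ot\kappa_\Sigma=0$ for all $G\not\subseteq Q$, in particular for $G=\fS_d$.

In the second case $K_G\ot\kappa_\Sigma=0$ for all $G\ne\fS_d$, by Lemma \ref{lem:kappa}(2). Hence $C_G\ot\kappa_\Sigma=0$ for these $G$, and $C\to K_{\fS_d}=\one$ becomes an isomorphism.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:C}}
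\begin{lem}\label{lem:telescopes}
Let $r\le m\le3$. Let $Z_T\in\{Y_T,L_T,M_T\}$ for each $T$, with $Z_T=M_T$ for at least one $T$. Then $U_m\ot C\ot\bigotimes_TZ_T=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:formal}(4) we may assume that no $Z_T$ equals $Y_T$, and by Corollary \ref{cor:support} that all $Z_T$ equal $M_T$. By d\'evissage of $C$ and Lemma \ref{lem:formal}(1), it suffices to prove $U_m\ot k_g\ot M_T=0$ when $gT\subseteq\{1,\dots,m\}$. The object $V=k_g\ot M_T\ot k_{g^{-1}}$ lies in $\cD(\fS_m)$, and \eqref{eq:coind} for $\Lambda=k$ identifies $E_{\fS_m}(U_m\ot V)$ with the homology of the underlying complex of $V$. This vanishes, as the underlying complex of $Y_T$ has finite-dimensional homology and $\xi_T$ has positive weight.
\end{proof}
Taking $r=2$, we obtain for $m=2,3$ and for each linear combination $\theta$ of the $u_t$
\begin{equation}\label{eq:primary}
U_m\ot C\ot\one[\theta^{-1}]=0.
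\end{equation}

\begin{thm}\label{thm:cells}
The bigraded vector space $\cW^3=E(U_3\ot C)$ is steep.
\end{thm}
\begin{proof}
Let $r=3$. By induction on Young subgroups, $C$ is a finite extension of shifts of the comodules $K_G$. Each $U_3\ot K_G$ is concentrated in bidegrees $(n,n)$ with $n\ge0$, so $U_3\ot C\ot\bigotimes_TL_T$ is steep by Proposition \ref{prop:steep}. By Lemmas \ref{lem:telescopes} and \ref{lem:uncone}(1) we can replace the factors $L_T$ by $Y_T$, one at a time, preserving steepness. Now $\bigotimes_TY_T$ is a product of cones of linear combinations of the $u_t$, and we can remove these one at a time by \eqref{eq:primary} and Lemmas \ref{lem:formal}(1) and \ref{lem:uncone}(1).
\end{proof}

\begin{defn}
We denote by $\xi\colon\cV\to\cV$ the map induced by $\xi\ot\Id_C$. To define $\zeta$, let $\Lambda=\Lambda_{\fS_2}\subset\fA_{\fS_3}$ and $t=(12)$. By Lemma \ref{lem:detect}(3), applied to $N\subset\Lambda$, the class $z$ lifts to a morphism $\tilde z\colon k_t\to\one$ in $\cD_\Lambda$. Its coinduction is a morphism $k_t\ot U_2\cong U_2\ot k_t\to U_2$ in $\cD(\fS_3)$, of bidegree $(3,1)$. Tensoring with $C$ we obtain
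\[
\zeta\colon\cW^2\cong E(k_t\ot U_2\ot C)\to E(U_2\ot C)=\cW^2.
\]
\end{defn}

\begin{thm}\label{thm:periodic}
The kernels and cokernels of $\zeta$ and $\xi$ are steep, and $\cW^2$ and $\cV$ are $\frac13$-bounded.
\end{thm}
\begin{proof}
By Lemma \ref{lem:product} and Theorem \ref{thm:cells}, $V\ot C$ is steep for every steep $V\in\cD(\fS_3)$. Taking $V=L$ proves the claim for $\xi$.

Let $F\in\cD_\Lambda$ be the cone of $\tilde z$, and let $V=\Coind F$. Then $E^N(F)=R'$, and $w$ acts on it as $a^2-b^2$, so $E^N(F\ot\one/w)$ is finite-dimensional. By Lemma \ref{lem:detect}(1) and \eqref{eq:coind}, $V\ot\one/w$ is steep in $\cD(\fS_3)$; hence $V\ot\one/w\ot C$ is steep.

Consider $Z=U_2\ot\one[w^{-1}]\ot C$. For each transposition $s$ we have $Z\ot\one[u_s^{-1}]=0$ by \eqref{eq:primary} and Lemma \ref{lem:formal}(1), and $Z\ot\bigotimes_s\one/u_s=0$ by Lemma \ref{lem:kappa}(3). Thus $Z=0$ by Lemma \ref{lem:formal}, and so $V\ot\one[w^{-1}]\ot C=0$. By Lemma \ref{lem:uncone}(1), $V\ot C$ is steep, which is the claim for $\zeta$. The last statement follows as in Lemma \ref{lem:uncone}(2).
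\end{proof}

\section{Non-vanishing of the periodic homology}\label{sec:nonzero}
\subsection{Dunkl elements}
The Fomin--Kirillov algebra has generators $[ij]=-[ji]$, for distinct $i,j\in\{1,\dots,d\}$, and relations
\[
[ij]^2=0,\qquad[ij][lm]=[lm][ij],\qquad[ij][jl]+[jl][li]+[li][ij]=0,
\]
for distinct $i,j,l,m$. By \cite[Lemma 5.1 and Theorem 7.1]{FK}, the Dunkl elements $\vartheta_i=\sum_{j\ne i}[ij]$ commute, and the elementary symmetric polynomials $e_1,\dots,e_d$ vanish on them; this holds over $\mathbb Z$.

The relations \eqref{eq:rel} differ from these by signs, which we correct in the spirit of \cite{Ven}. Let $\Cl$ be the Clifford algebra over $k$ of the root lattice of $\fS_d$, for the quadratic form with value $1$ on the roots $\alpha_{ij}$. The roots are invertible in $\Cl$, orthogonal roots anticommute, and $\alpha_{ij}\alpha_{jl}=\alpha_{jl}\alpha_{li}=\alpha_{li}\alpha_{ij}$. Hence the elements $[ij]=x_{(ij)}\ot\alpha_{ij}$ of the ordinary tensor product $\fB\ot\Cl$ satisfy the Fomin--Kirillov relations, and we obtain a map of algebras
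\[
S:=k[\vartheta_1,\dots,\vartheta_d]/(e_3)\to\fB\ot\Cl.
\]

\begin{defn}
For a finite object $Z\in\cD_\fB$, we denote by $\Psi(Z)$ the complex of $S$-modules $Z\ot\Cl$, considered in the quotient of the bounded derived category of $S$ by the perfect complexes. This defines an exact functor $\Psi$.
\end{defn}

\begin{lem}\label{lem:Psi}
We have $\Psi(\one)\ne0$. Each $\Psi(u_t)$ is nilpotent, and $\Psi(\chi_T)$ is invertible for each three-element set $T$.
\end{lem}
\begin{proof}
The ring $S$ is singular at the origin, so $k$ is not perfect and $\Psi(\one)\ne0$. As $e_3$ is cubic, $\Ext_S^{n,n}(k,k)$ is the $n$th exterior power of $k^d$. The map $\Psi(u_t^j)$ is given by a matrix with entries in $\Ext_S^{2j,2j}(k,k)$, so it vanishes for $2j>d$.

For the last claim we take $T=\{1,2,3\}$ to simplify the notation. The right action of $S$ on $M=\fB_{\fS_T}\ot\Cl$ factors through $\bar S=S/(e_1,e_2,\vartheta_4,\dots,\vartheta_d)$. This ring has dimension $6$, so it is the quotient of $S$ by a regular sequence, and is perfect. The space $M$ is spanned by elements of $\Cl$ multiplied on the right by words in $[12],[23],[31]$. Modulo $M\vartheta_1+M\vartheta_2$, the last letter of such a word can be replaced by any other, so words of length at least $2$ vanish and words of length $1$ agree. Hence $M$ is generated over $\bar S$ by $2\dim\Cl$ elements. Since $\dim M=12\dim\Cl$, it is free over $\bar S$, and perfect over $S$.

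By Lemma \ref{lem:Lfinite} and (K2), $\rho L_T$ is isomorphic to a bounded complex of finitely generated injective $\fB_{\fS_T}$-modules. These are free, because a finite-dimensional braided Hopf algebra is Frobenius. Thus $\Psi(\one/u\ot\one/\chi_T\ot\one/w)=0$. The maps being coned off in the two outer factors are nilpotent after applying $\Psi$, since this holds on each cell. A nilpotent self-map is invertible only on the zero object, so $\Psi(\one/\chi_T)=0$.
\end{proof}

\begin{thm}\label{thm:nonzero}
Neither $\cV$ nor $\cW^2$ is steep. Consequently, $\xi$ and $\zeta$ are not locally nilpotent.
\end{thm}
\begin{proof}
Let $F=Y\ot\bigotimes_TY_T$ and $f=\Id_Y\ot\bigotimes_T\xi_T$, where $T$ ranges over the set $\Sigma$ of all three-element subsets. By Lemma \ref{lem:Psi}, $\Psi(\rho F)$ is obtained from $\Psi(\one)$ by repeatedly taking cones of nilpotent self-maps, so it is non-zero. Moreover $\Psi(\rho f)$ is invertible, by Proposition \ref{prop:lift} and induction on the cells. Hence $f$ is not nilpotent. As $F$ is finite, $F[f^{-1}]\ne0$, i.e. $Y\ot\kappa_\Sigma\ne0$. By Corollary \ref{cor:support} we have $Y\ot C\ot\kappa_\Sigma\ne0$.

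If $Y\ot C$ were steep, so would be $Y\ot C\ot\bigotimes_TY_T$, and its telescope along maps of bidegree $(6,2)$ would vanish. So $\cV$ is not steep.

The object $\one/u\in\cD(\fS_2)$ is steep, by Lemma \ref{lem:detect}(1) applied to $\fB_{\fS_2}$. If $\cW^2$ were steep, then $\one/u\ot C$ would be steep by Lemma \ref{lem:product}, and so would be $Y\ot C$, which is an extension of two shifts of it. So $\cW^2$ is not steep.

In particular both spaces have a non-zero class in the range $5i\le2n-c$ in which $\xi$ and $\zeta$ are bijective, and both maps preserve this range.
\end{proof}

\subsection{Rational Betti numbers}
\begin{cor}\label{cor:betti}
For every $\sigma\in\mathbb Z$ the numbers $\dim H_i(\CHur_{3i-\sigma};\bQ)$ are bounded independently of $i$. For some $\sigma$, infinitely many of them are non-zero.
\end{cor}
\begin{proof}
Let $k=\bQ$. By Theorem \ref{thm:periodic}, $\cW^2$ is $\frac13$-bounded and has bounded dimension along each line $3i-n=\sigma$. The same holds for $E(\one/u\ot C)$, by Lemma \ref{lem:product} and because $E_{\fS_2}(\one/u)$ is steep and of finite type.

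By Corollary \ref{cor:support} for $r=2$, inverting the right action of one $u_t$ on $E(C)$ inverts all of them, and gives $H_*(\HM(\fS_d);\bQ)[\pi_0^{-1}]$. This is the homology of the group completion, which vanishes in degrees $i\ge2$ by \cite[Subsection 6.5]{Bia} or \cite[Corollary 5.4]{RW}. By Lemma \ref{lem:formal}(3), the left action of $u$ is then locally nilpotent on $E(C)_{*,i}$ for $i\ge2$, and therefore
\[
\dim E(C)_{n,i}\le\sum_{j\ge1}\dim E(\one/u\ot C)_{n+2j,i+1}.
\]
Along a line, this sum has a bounded number of non-zero terms, each of bounded size.

If $E(C)$ had finite support on each line, so would $\cV$, contradicting Theorem \ref{thm:nonzero}.
\end{proof}

\appendix
\section{Deferred proofs}
\subsection{Proof of Lemma \ref{lem:free}}\label{app:free}
Let $\nabla\phi=\sum\phi'\ot\phi''$ be the coproduct of $\fA$, dual to the product of $U$. A subalgebra $\Lambda$ is admissible if and only if $\nabla\Lambda\subseteq\Lambda\ot\fA$. Dualising the multiplicativity of $\Delta$ gives
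\[
\nabla(\phi\psi)=\sum\pm\,\phi'\psi'\ot\big({}^{\omega(\psi')^{-1}}\phi''\big)\psi'',
\]
and the first statement follows since each $x_t$ is primitive.

For the second statement we adapt the classical argument of Milnor and Moore. Let $\Lambda$ be admissible, with augmentation ideal $\Lambda_+$, and choose homogeneous elements $\psi_j\in\fA$ lifting a basis $\bar\psi_j$ of $\fA/\Lambda_+\fA$; they generate $\fA$ as a left $\Lambda$-module. Suppose that $\sum\phi_j\psi_j=0$ is a non-trivial homogeneous relation with $\phi_j\in\Lambda$, and let $n$ be the largest weight of a $\psi_j$ with $\phi_j\ne0$. Apply $\nabla$, project the first factor to $\fA/\Lambda_+\fA$, and take the component in which this factor has weight $n$. We obtain
\[
\sum\pm\,\bar\psi_j\ot{}^{\omega(\psi_j)^{-1}}\phi_j=0,
\]
where the sum is over the $\psi_j$ of weight $n$. This is a contradiction, so $\fA$ is a free left $\Lambda$-module. The same argument with $\fA/\fA\Lambda_+$ shows that it is a free right $\Lambda$-module.

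If $\Lambda'\subseteq\Lambda$ are admissible, then $\Lambda$ is a direct summand of the free $\Lambda'$-module $\fA$. It is therefore projective, and hence free, as $\Lambda'$ is connected and $\Lambda$ is concentrated in non-negative weights.

\subsection{Proof of Proposition \ref{prop:lift}}\label{app:lift}
We work in $\cD(\fS_3)$. Let $K=\Coind\one$ be coinduced from $\fB$. It is concentrated in bidegrees $(n,n)$, with $K_0=\one$ and $K_1=0$. So $K_2$ is a trivial subcomodule of $K/\one$, and the quotient is concentrated in degrees at least $3$. Hence the map
\[
R_4\ot K_2\to E(K/\one)_{6,2}
\]
is surjective. The boundary map $E(K/\one)_{6,2}\to E(\one)_{6,1}$ is also surjective, because $E(K)=E^\fB(\one)$ vanishes in degree $1$ by the proof of Lemma \ref{lem:chi}. From \eqref{eq:R4} we deduce the following statement.
\begin{itemize}
\item[$(*)$] Every morphism $\one\to K/\one$ of bidegree $(6,2)$, and every morphism $\one\to\one$ of bidegree $(6,1)$, has the form $f_0\circ u+f_1\circ wu_a+f_2\circ wu_b$.
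\end{itemize}

For a morphism $f\colon\one\to Z$ we write $\langle f\rangle=\Id_{\one/u}\ot f\ot\Id_{\one/w}$. We first show $\Id_{\one/u}\ot u=0$; it suffices to do this in $\cD(\fS_2)$. The cells of $\one/u$ have bidegrees $(0,0)$ and $(2,1)$, and $E_{\fS_2}(\one/u)_{n,i}=H_i(\mathrm{Br}_n,\mathrm{Br}_{n-2};k)$ vanishes for $(n,i)=(2,0)$ and $(4,1)$. So $\one/u$ has no non-zero self-map of bidegree $(2,0)$. In particular $\langle u\rangle=0$.

Next we show $\langle wu_s\rangle=0$ for $s=a,b$. Let $\iota\colon\one\to\one/w$ and $\partial\colon\one/w\to\one$ be the inclusion of the bottom cell and the projection to the top cell. Since $(w\ot\Id)\iota=\iota w=0$, we have $w\ot\Id_{\one/w}=\gamma\partial$ for some $\gamma\colon\one\to\one/w$ of bidegree $(4,1)$. The element $\partial\gamma\in R_2$ satisfies $(\partial\gamma)\partial=\pm w\partial=0$, so it is a scalar multiple of $w$. It is also killed by $w$, whereas $w^2\ne0$. Thus $\partial\gamma=0$, and $\gamma=\iota\gamma_0$ for a self-map $\gamma_0$ of $\one$. We obtain
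\[
wu_s\ot\Id_{\one/w}=\iota\circ u_s\gamma_0\circ\partial.
\]
By $(*)$, $u_s\gamma_0$ is the sum of a multiple of $w$ and a multiple of $u$. The first is killed by $\iota$, and the second by $\Id_{\one/u}\ot-$. This proves $\langle wu_s\rangle=0$.

Finally, let $\hat\chi\colon\one\to K$ be adjoint to $\chi$, and let $o\colon\one\to K/\one$ be its composition with the projection. By $(*)$ and the two previous paragraphs, $\langle o\rangle=0$. Hence $\langle\hat\chi\rangle\colon Y\to\one/u\ot K\ot\one/w$ lifts to a morphism $\xi\colon Y\to Y$. The counit $\rho K\to\one$ is a retraction of $\one\to\rho K$ and sends $\rho\hat\chi$ to $\chi$. Applying $\rho$ and composing with the counit, we get $\rho(\xi)=\Id_{\one/u}\ot\chi\ot\Id_{\one/w}$.

\end{document}
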